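\documentclass[a4paper,oneside,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}[1]{\mathbf 1[#1]}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Var}{Var}

\title{Replicas and Continuity of the Ising Model's Spontaneous Magnetization without Reflection Positivity}
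\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every ferromagnetic Ising model on $\Z^d$, $d\ge2$, with a translation invariant, summable and irreducible pair interaction has zero spontaneous magnetization at its critical temperature. No reflection positivity, lattice symmetry or rate of decay is assumed. In fact, long range order survives every perturbation of the couplings which is small in $\ell^1$. The main tool is a Gaussian domination bound valid for all such ferromagnets, obtained by viewing two replicas of the system as a four-state clock model. It settles the question whenever the associated random walk is transient, which includes a range of one dimensional models. For the recurrent case in two dimensions it is combined with a four-replica inequality and an entropy estimate. In one dimension some restriction is necessary, as the $1/r^2$ model shows.
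\end{abstract}

\section{Introduction}

One of the oldest questions about the Ising ferromagnet is whether its spontaneous magnetization appears gradually or with a jump. The answer is not expected to depend on the details of the interaction. The known proofs do depend on them, since they use planarity, reflection positivity, or an expansion around mean field behavior.

Our purpose is to remove this dependence. Aizenman, Duminil-Copin and Sidoravicius \cite{ADS15} reduced the problem to the absence of long range order in the critical state with free boundary conditions. They verified this criterion for reflection positive interactions whose associated random walk is transient. We show that it holds for every interaction in their class when $d\ge2$. The new ingredient is an infrared bound which needs no reflections. Its constant deteriorates as the magnetization tends to zero, but this does no harm when the task is to exclude a jump.

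The cases which are settled include all finite range models in two and three dimensions. The statement is specific to Ising spins: it is false for Potts models with a large number of states.

\subsection{Notation}

We consider spins $\sigma_x=\pm1$ on $\Z^d$, with the Hamiltonian
\[
H(\sigma)=-\sum_{\{x,y\}}J_{x,y}\sigma_x\sigma_y-h\sum_x\sigma_x ,
\]
where $J_{x,y}=J_{y,x}$ and $J_{x,x}=0$. As in \cite{ADS15}, the couplings are taken to be:
\begin{itemize}\setlength{\itemsep}{0pt}
\item[\bf C1] translation invariant: $J_{x,y}=J_{0,y-x}$;
\item[\bf C2] ferromagnetic: $J_{x,y}\ge0$;
\item[\bf C3] summable: $\|J\|:=\sum_x|J_{0,x}|<\infty$;
\item[\bf C4] irreducible: the set $\{x:J_{0,x}>0\}$ generates the group $\Z^d$.
\end{itemize}
For $h\ge 0$, the infinite volume state with plus boundary conditions is denoted by $\langle\cdot\rangle^+_{\beta,h}$. The zero field state with free boundary conditions is $\langle\cdot\rangle^0_\beta$. We set
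\[
m(\beta,h):=\langle\sigma_0\rangle^+_{\beta,h},\qquad m^*(\beta):=m(\beta,0),\qquad \beta_c:=\inf\{\beta:m^*(\beta)>0\}.
\]
One has $\beta_c>0$, and $\beta_c<\infty$ if $d\ge2$. Since $m^*(\beta)$ depends only on $K=\beta J$, we also write it as $m^*[K]$. The Dirichlet form of the couplings and its symbol are
\[
\calE(f,g):=\sum_{\{x,y\}}J_{x,y}(f_x-f_y)(g_x-g_y),\qquad E(p):=\sum_xJ_{0,x}(1-\cos p\cdot x).
\]
The random walk with steps proportional to $J$ is transient exactly when
\begin{equation}\label{eq:transient}
\int_{[-\pi,\pi]^d}\frac{dp}{E(p)}<\infty .
\end{equation}
Condition {\bf C4} gives $E(p)\ge c|p|^2$ on $[-\pi,\pi]^d$, so \eqref{eq:transient} always holds for $d\ge3$. Throughout, $|\cdot|$ is the supremum norm, $\tau_x$ is the shift by $x$, and $Q_N:=\{0,\dots,N-1\}^d$.

We use freely the Griffiths, FKG and GHS inequalities, and the following standard facts (see \cite{FV17,ADS15}). The plus state is translation invariant and ergodic. The function $h\mapsto m(\beta,h)$ is continuous on $[0,\infty)$ and tends to $1$. The free correlations are left continuous in $\beta$. For $h>0$ the truncated correlations are summable, with $\sum_x\langle\sigma_0;\sigma_x\rangle^+_{\beta,h}\le1/(\beta h)$.

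\subsection{The continuity question}

As $m^*$ is right continuous, it is continuous at $\beta_c$ if and only if $m^*(\beta_c)=0$. This is in turn equivalent to uniqueness of the Gibbs state at $\beta_c$ \cite{LML72}. We shall use two general results, both valid under {\bf C1--C4}.

\begin{thmA}[{\cite[Theorem 1.2]{ADS15}}]
If the infimum over finite sets $B\ne\emptyset$ of $|B|^{-2}\sum_{x,y\in B}\langle\sigma_x\sigma_y\rangle^0_{\beta_c}$ is zero, then $m^*(\beta_c)=0$.
\end{thmA}

\begin{thmB}[Raoufi \cite{Rao20}]
At $h=0$ and any $\beta$, every translation invariant Gibbs state is a convex combination of the plus and minus states. The function $m^*$ is continuous at every $\beta\ne\beta_c$.
\end{thmB}

Neither result excludes a jump at $\beta_c$. Both apply to the chain with $J_{x,y}=|x-y|^{-2}$, for which $m^*(\beta_c)>0$ \cite{ACCN88}.

\subsection{Statement of the main results}

\begin{theorem}\label{thm:main}
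Let $J$ satisfy {\bf C1--C4}. Assume that $d\ge2$, or that $d=1$ and \eqref{eq:transient} holds. Then
\[
m^*(\beta_c)=0 .
\]
Hence there is a single Gibbs state at $\beta_c$, and $m^*$ is continuous on $[0,\infty)$.
\end{theorem}

For $d\ge2$ this is a consequence of a stronger statement.

\begin{theorem}\label{thm:stability}
Let $d\ge2$, let $J$ satisfy {\bf C1--C4}, and suppose that $m^*(\beta)>0$. There is $\delta>0$ such that $m^*[K]>0$ for every interaction $K$ which satisfies {\bf C1--C3} and $\|K-\beta J\|\le\delta$.
\end{theorem}

Both theorems rest on the following bounds.

\begin{theorem}[Gaussian domination and infrared bound]\label{thm:IR}
Let $d\ge1$ and let $J$ satisfy {\bf C1--C3}. Let $\beta>0$, $h\ge0$ and $m=m(\beta,h)$. For every finitely supported $f:\Z^d\to\mathbb R$,
\begin{equation}\label{eq:GD}
\big\langle e^{\beta m\,\calE(f,\sigma)}\big\rangle^+_{\beta,h}\le e^{\beta\,\calE(f,f)} .
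\end{equation}
If $h>0$, then at every $p$ with $E(p)>0$,
\begin{equation}\label{eq:IR}
\sum_xe^{ip\cdot x}\langle\sigma_0;\sigma_x\rangle^+_{\beta,h}\le\frac{2}{\beta\,m^2E(p)} .
\end{equation}
\end{theorem}

\noindent{\bf Remarks:}
\begin{enumerate}
\item[i.] In $d\ge2$, Theorem~\ref{thm:main} covers the entire class {\bf C1--C4}. In $d=1$ it covers, for example, all $J$ with $J_{0,x}\ge c|x|^{-2}(\log|x|)^{1+\eps}$ for large $|x|$. On the other side, an ordered chain has a jump if $\sum_{x>0}\min(x,n)J_{0,x}=O(\log n)$ \cite{ACCN88,WLCY26}. We do not settle the recurrent chains which violate this last bound.
\item[ii.] The classical infrared bound \cite{FSS76,FILS78} does not have the factor $m^{-2}$, and we do not know how to remove it. This is why \eqref{eq:decay} below has the exponent $(d-2)/2$, whereas reflection positivity gives $d-2$.
\item[iii.] The argument for the transient case extends to amenable transitive graphs; see Remark~\ref{rem:graphs}.
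\end{enumerate}

\subsection{Applications to critical correlations and to truncation}

For a finite set $B$ let
\[
g(B):=\int_{[-\pi,\pi]^d}\Big|\frac1{|B|}\sum_{x\in B}e^{ip\cdot x}\Big|^2\frac{1}{E(p)}\frac{dp}{(2\pi)^d}.
\]

\begin{corollary}\label{cor:decay}
Assume {\bf C1--C4} and \eqref{eq:transient}. Then $\beta_c\le 8g(\{0\})$, and for every $0<\beta\le\beta_c$ and every finite $B\neq\emptyset$,
\begin{equation}\label{eq:sqrt}
\frac1{|B|^2}\sum_{x,y\in B}\langle\sigma_x\sigma_y\rangle^0_\beta\le\sqrt{8g(B)/\beta}.
\end{equation}
In particular, for $d\ge3$ there is $C=C(J)$ such that
\begin{equation}\label{eq:decay}
\frac1{N^{2d}}\sum_{x,y\in Q_N}\langle\sigma_x\sigma_y\rangle^0_{\beta_c}\le C\,N^{-(d-2)/2}.
\end{equation}
\end{corollary}

Theorem~\ref{thm:stability} shows that in $d\ge2$ the tail of the interaction is never essential for ordering.

\begin{corollary}\label{cor:trunc}
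Let $d\ge2$, let $J$ satisfy {\bf C1--C4}, and put $J^R_{x,y}:=J_{x,y}\ind{|x-y|\le R}$. Then $\beta_c(J^R)\to\beta_c(J)$ as $R\to\infty$.
\end{corollary}

\subsection{Past results on continuity at $\beta_c$}

For the nearest neighbor model, continuity is due to Yang \cite{Yan52} in $d=2$, to Aizenman and Fern\'andez \cite{AF86} in $d\ge4$, and to \cite{ADS15} in $d=3$. The last two works use reflection positivity. Corollary~1.4 of \cite{ADS15}, which treats reflection positive models satisfying \eqref{eq:transient}, is the closest predecessor of Theorem~\ref{thm:main}.

Without reflection positivity, continuity is known for planar biperiodic models \cite{DL19} and for nonamenable groups \cite{Hut23}. It is also known above the upper critical dimension, when the dimension is large or the interaction is sufficiently spread out \cite{Sak07,HHS08}. To our knowledge it was open for general finite range interactions in $d=2$ and $d=3$. For finite range models at $\beta>\beta_c$, a finite size description of the ordered phase follows from Bodineau's slab theorem \cite{Bod05}.

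The analogous question for Bernoulli percolation was answered in 2026 through a proof of the inequality conjectured by Kozma and Nitzan \cite{KN24}; see \cite{BR26} for an account. That inequality has been extended to the random cluster model \cite{JLS26}. It is not used here.

Several of our ingredients are classical. The equivalence of two Ising replicas with the four-state clock model goes back to Suzuki \cite{Suz67}. The fact that phases in the couplings can only lower the partition function is the diamagnetic inequality \cite{BFS79}; see \cite{MMP78,EL23} for related inequalities in abelian spin systems. The four-replica transformation is that of Ellis and Monroe \cite{EM75}, and the inequality we draw from it is an analogue of the monogamy inequality for minimal cuts \cite{HHM13}. Conditioning on a sparse random sample of spins is a form of the pinning argument of \cite{Mon08}. What appears to be new is Theorem~\ref{thm:IR}, and the use of these tools to prove Proposition~\ref{prop:LD}.

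\section{The replica representations and their consequences}

\subsection{Two replicas and Gaussian domination}

Below, a real function $a$ on pairs of sites is always antisymmetric: $a_{x,y}=-a_{y,x}$.

\begin{lemma}\label{lem:dia}
Consider the Ising measure on a finite set with weight proportional to $\exp(\sum_{\{x,y\}}K_{x,y}\sigma_x\sigma_y+\sum_xb_x\sigma_x)$, where $K_{x,y}\ge0$ and $b_x\ge0$. If $\sigma,\sigma'$ are independent samples, then for every $a$,
\begin{equation}\label{eq:dia}
\E\exp\Big(\sum_{\{x,y\}}K_{x,y}a_{x,y}(\sigma_x\sigma'_y-\sigma'_x\sigma_y)\Big)\le\exp\Big(\sum_{\{x,y\}}K_{x,y}a_{x,y}^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
The variable $s_x:=\frac12(\sigma_x+\sigma'_x)+\frac i2(\sigma_x-\sigma'_x)$ ranges over $\{1,i,-1,-i\}$, and
\[
s_x+\bar s_x=\sigma_x+\sigma'_x,\qquad 2s_x\bar s_y=(\sigma_x\sigma_y+\sigma'_x\sigma'_y)+i(\sigma_x\sigma'_y-\sigma'_x\sigma_y).
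\]
For complex couplings with $\zeta_{y,x}=\bar\zeta_{x,y}$, define
\[
\mathcal Z(\zeta):=\sum_s\exp\Big(\sum_{\{x,y\}}(\zeta_{x,y}s_x\bar s_y+\bar\zeta_{x,y}\bar s_xs_y)+\sum_xb_x(s_x+\bar s_x)\Big)>0 .
\]
The sum of $s^k\bar s^{\,l}$ over the fourth roots of unity is $0$ or $4$. Expanding the exponential therefore presents $\mathcal Z$ as a power series in $\zeta,\bar\zeta$ with nonnegative coefficients. It follows that $\mathcal Z(\zeta)\le\mathcal Z(|\zeta|)$.

Take $\zeta_{x,y}=K_{x,y}(1-ia_{x,y})$. The left side of \eqref{eq:dia} is then $\mathcal Z(\zeta)/\mathcal Z(K)$. Since $s_x\bar s_y+\bar s_xs_y\le2$,
\[
\frac{\mathcal Z(|\zeta|)}{\mathcal Z(K)}\le\exp\Big(2\sum_{\{x,y\}}K_{x,y}\big(\sqrt{1+a_{x,y}^2}-1\big)\Big)\le\exp\Big(\sum_{\{x,y\}}K_{x,y}a_{x,y}^2\Big).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:GD}
Assume {\bf C1--C3}, and let $h\ge0$ and $m=m(\beta,h)$. For every bounded $a$ with $\sum J_{x,y}|a_{x,y}|<\infty$,
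\begin{equation}\label{eq:GDa}
\Big\langle\exp\Big(\beta m\sum_{\{x,y\}}J_{x,y}a_{x,y}(\sigma_x-\sigma_y)\Big)\Big\rangle^+_{\beta,h}\le\exp\Big(\beta\sum_{\{x,y\}}J_{x,y}a_{x,y}^2\Big).
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that $a$ vanishes outside finitely many pairs. Plus boundary conditions act as nonnegative fields, so \eqref{eq:dia} holds in every large box, and hence in the state $\langle\cdot\rangle^+_{\beta,h}$. There the average of $\sigma_x\sigma'_y-\sigma'_x\sigma_y$ over $\sigma'$ is $m(\sigma_x-\sigma_y)$. Jensen's inequality in $\sigma'$ gives \eqref{eq:GDa}. The general case follows by dominated convergence.
\end{proof}

This is all that is needed in the transient case, for which the reader may proceed to Section~\ref{sec:transient}.

\subsection{Four replicas and the cost of irregular patterns}

For the rest of this section we absorb $\beta$ into $J$, assume {\bf C1--C4}, and suppose that $m:=m^*[J]>0$. We write $\mu$ for the plus state at zero field. For an integer $\ell$, the set $x+Q_\ell$ is called the \emph{cell} at $x$. Its mean spin and its \emph{label} are
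\[
\phi_x:=\ell^{-d}\sum_{y\in x+Q_\ell}\sigma_y,\qquad
w_x:=\begin{cases}\pm1&\text{if }|\phi_x\mp m|\le m/100,\\0&\text{otherwise.}\end{cases}
\]
By ergodicity, $\phi_0\to m$ in $L^1(\mu)$ as $\ell\to\infty$.

A region in which all labels are $-1$ costs only its boundary. The next lemma shows that, on any set of cells, some pattern of labels has a cost proportional to the number of cells, with a constant as large as we wish.

\begin{lemma}\label{lem:pattern}
For every $\lambda>0$ the following holds for all sufficiently large $\ell$. Let $T\subset\Z^d$ be finite, and suppose that each site lies in at most $2^d$ of the cells at points of $T$. Then there is $s\in\{-1,1\}^T$ with
\[
\mu(w_x=s_x\text{ for all }x\in T)\le e^{-\lambda m|T|/12}.
\]
\end{lemma}

\begin{proof}
For $U\subset T$ and $x\in T\setminus U$ put
\[
\Psi(U):=\log\mu\Big[\exp\Big(\lambda\sum_{y\in T\setminus U}\phi_y-\lambda\sum_{y\in U}\phi_y\Big)\Big],\qquad D_x(U):=\Psi(U)-\Psi(U\cup\{x\}).
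\]
We first prove that for disjoint sets $U_1,U_2,U_3\subset T\setminus\{x\}$,
\begin{equation}\label{eq:four}
D_x(U_1)+D_x(U_2)+D_x(U_3)\ge D_x(\emptyset).
\end{equation}
Take independent samples $\sigma^1,\dots,\sigma^4$ of $\mu$ and, following \cite{EM75}, set $\theta^i_y:=\frac12\sum_j\sigma^j_y-\sigma^i_y$. This change of variables is orthogonal, and $\sum_i\theta^i_y=\sum_j\sigma^j_y$. In a finite volume the Boltzmann weight is therefore a power series in the $\theta$'s with nonnegative coefficients. The sixteen values of $(\theta^1_y,\dots,\theta^4_y)$ are the eight vectors $\pm2e_i$ and the eight sign vectors with product $+1$. The sum of any monomial over these values is nonnegative. Thus every monomial in the $\theta$'s has nonnegative expectation under $\mu^{\otimes4}$.

Let $\Theta^i_y$ be the mean of $\theta^i$ over the cell at $y$. Write each of
\[
\sum_{i\le3}\Psi(U_i)+\Psi(\{x\})\qquad\text{and}\qquad\sum_{i\le3}\Psi(U_i\cup\{x\})+\Psi(\emptyset)
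\]
as the logarithm of a single expectation under $\mu^{\otimes4}$. In both exponents, a point $y\in U_i$ contributes $2\lambda\Theta^i_y$, and any other point $y\ne x$ contributes $\lambda\sum_i\Theta^i_y$. The point $x$ contributes $2\lambda\Theta^4_x$ to the first exponent and $-2\lambda\Theta^4_x$ to the second. Expanding the exponentials shows that the first expression is at least the second, which is \eqref{eq:four}.

By the FKG inequality,
\[
D_x(\emptyset)\ge\log\frac{\mu[e^{\lambda\phi_0}]}{\mu[e^{-\lambda\phi_0}]}.
\]
The right side tends to $2\lambda m$ as $\ell\to\infty$, so it is at least $\lambda m$ for large $\ell$. Let $U^p$ contain each point of $T$ independently with probability $p$. For $p\le1/3$, three copies of $U^p\setminus\{x\}$ can be coupled so as to be disjoint. Hence \eqref{eq:four} gives
\[
-\frac{d}{dp}\E\,\Psi(U^p)=\sum_{x\in T}\E\,D_x(U^p\setminus\{x\})\ge\tfrac13\lambda m|T| .
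\]
Integrating over $[0,1/3]$, we find a set $U$ with $\Psi(U)\le\Psi(\emptyset)-\lambda m|T|/9$.

The tilt defining $\Psi(\emptyset)$ is a nonnegative field of size at most $2^d\lambda\ell^{-d}$ at each site. For large $\ell$, the magnetization in a uniform field of that size is at most $1.01\,m$. By convexity and the Griffiths inequality, $\Psi(\emptyset)\le1.01\,\lambda m|T|$. Finally, let $s=-1$ on $U$ and $s=1$ on $T\setminus U$. Then
\[
\Psi(U)\ge\log\mu(w=s\text{ on }T)+0.99\,\lambda m|T| .
\]
The claim follows, since $\frac19-0.02\ge\frac1{12}$.
\end{proof}

\subsection{Large deviations of the block magnetization}

Let $d\ge2$. For an integer $r$ and $v\in\Z^d$, let $B_v:=rv+Q_r$ be the \emph{block} at $v$, and let $M_v$ be the mean spin in $B_v$. We measure the failure of order near $B_v$ by
\[
Y_v:=\big||M_v|-m\big|+|M_v-M_{v+e_1}|+|M_v-M_{v+e_2}|\ \in[0,5],\qquad \overline Y_L:=L^{-d}\sum_{v\in Q_L}Y_v .
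\]

\begin{proposition}\label{prop:LD}
For all $A,\eta>0$ there is $r$ such that $\mu(\overline Y_L\ge\eta)\le e^{-AL^d}$ for all large $L$.
\end{proposition}

In $d=2$, Gaussian domination alone charges only a constant for a domain wall which is spread over a block. We shall see that a bounded amount of information per block locates the walls sharply, and that sharp walls cost much more.

We use two auxiliary facts. The first is the Sauer--Shelah lemma \cite{Sau72}. Say that a family of sign patterns on at most $n$ points \emph{shatters} a set $T$ if its restrictions to $T$ give all of $\{-1,1\}^T$. A family which shatters no set of more than $k$ points has at most $\sum_{j\le k}\binom nj$ members. The second fact is a consequence of Theorem~B, derived in Appendix~\ref{app}.

\begin{lemma}\label{lem:local}
Let $F$ be a local function with $F(-\sigma)=F(\sigma)$, and let $\eps>0$. There is $\delta>0$ such that, for all large $N$ and every event $\calA$ with $\mu(\calA)\ge e^{-\delta N^d}$,
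\[
N^{-d}\sum_{x\in Q_N}\mu[F\circ\tau_x\mid\calA]\le\mu[F]+\eps .
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:LD}]
Put $n:=L^d$ and $N:=rL$. It suffices to choose $r$ so that, for large $L$, every event $\calA$ with $\mu(\calA)\ge e^{-An}$ satisfies $\mu[\overline Y_L\mid\calA]<\eta$. Indeed, $\calA=\{\overline Y_L\ge\eta\}$ cannot then be such an event.

Fix such an $\calA$, and let $\sigma$ have law $\mu(\cdot\mid\calA)$. List the $n$ blocks in $Q_N$. In the $j$-th block pick a uniform point $X_j$, independently of each other and of $\sigma$. Let $W_j:=w_{X_j}$, and let $\calG$ be the $\sigma$-algebra generated by $X=(X_j)$ and $W=(W_j)$. We use $\bbP,\E$ for the joint law and $\mathsf H$ for the Shannon entropy, and we abbreviate
\[
\Av[f_x]:=N^{-d}\sum_{x\in Q_N}\E[f_x],\qquad I(\eps):=-\eps\log\eps-(1-\eps)\log(1-\eps).
\]
Constants $C$ depend only on $J$, $d$ and $A$. The symbol $o(1)$ refers to $L\to\infty$, uniformly in $\calA$. For bounded $f$, a shift by $O(r)$ changes $\Av[f_x]$ by $o(1)$.

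The parameters are chosen in the following order: an integer $k$, then $\eps\in(0,\frac12)$, then $\lambda:=12(A+2)/(m\eps)$, then $\ell$, and finally $r\ge\max(k,\ell)$.

\paragraph{Step 1: most cells are ordered.}
Let $F:=\frac{100}m\big||\phi_0|-m\big|$. This function dominates both $\ind{w_0=0}$ and $|\phi_0-mw_0|$. Take $\ell$ so large that Lemma~\ref{lem:pattern} applies and $\mu[F]\le\eps/2$. Since $An=Ar^{-d}N^d$, Lemma~\ref{lem:local} gives, for $r$ and then $L$ large enough,
\begin{equation}\label{eq:s1}
\Av\big[\ind{w_x=0}\big]\le\eps,\qquad\Av\big[|\phi_x-mw_x|\big]\le\eps .
\end{equation}

\paragraph{Step 2: the sample has little entropy.}
Fix the value of $X$. Each site lies in at most $2^d$ of the sampled cells, because $\ell\le r$. Let $\calF$ be the set of $s\in\{0,\pm1\}^n$ with $\mu(W=s)\ge e^{-(A+2)n}$. Then $\mu(W\notin\calF\mid\calA)\le3^ne^{-2n}$.

Consider the members of $\calF$ which have a given set of zeros. If they shatter a set $T$ of the remaining indices, then every sign pattern on $T$ has $\mu$-probability at least $e^{-(A+2)n}$. By Lemma~\ref{lem:pattern} and the choice of $\lambda$, this forces $|T|\le\eps n$. By the Sauer--Shelah lemma there are therefore at most $e^{nI(\eps)}$ such members.

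Let $Z:=\{j:W_j=0\}$. By \eqref{eq:s1} and the concavity of $I$, we have $\mathsf H(Z\mid X)\le nI(\eps)$. Revealing first $Z$, then whether $W\in\calF$, and then $W$, we get for large $L$
\begin{equation}\label{eq:s2}
\mathsf H(W\mid X)\le nI(\eps)+\log2+nI(\eps)+3^ne^{-2n}\,n\log3\le3nI(\eps).
\end{equation}

\paragraph{Step 3: the sample predicts most labels.}
For $x$ in the $j$-th block, $\mathsf H(w_x\mid\calG)\le\mathsf H(w_x\mid X_{<j},W_{<j})$. The point $X_j$ is uniform in this block and independent of $\sigma$ and of the other points. So the average of the right side over the block is $\mathsf H(W_j\mid X,W_{<j})$. By the chain rule and \eqref{eq:s2},
\[
N^{-d}\sum_{x\in Q_N}\mathsf H(w_x\mid\calG)\le3I(\eps).
\]
Let $\widehat w_x$ be a most likely value of $w_x$ given $\calG$. For any probability vector $(p_i)$, the quantity $1-\max p_i\le-\log\max p_i$ is at most the entropy. Hence $\Av[\ind{w_x\ne\widehat w_x}]\le3I(\eps)$.

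Define the predicted profile and its cell averages,
\[
u_x:=\E[\sigma_x\mid\calG],\qquad\bar u_x:=\E[\phi_x\mid\calG]=\ell^{-d}\sum_{y\in x+Q_\ell}u_y .
\]
Since $\widehat w_x$ is $\calG$-measurable, $\E|\bar u_x-m\widehat w_x|\le\E|\phi_x-m\widehat w_x|$. Together with \eqref{eq:s1} and $\eps\le I(\eps)$, this gives
\begin{equation}\label{eq:s3}
\Av\big[|\bar u_x-mw_x|\big]\le13\,I(\eps).
\end{equation}

\paragraph{Step 4: the predicted profile is smooth.}
Given $X$ and $W=s$, the law of $\sigma$ is $\mu(\cdot\mid\calA')$, where $\calA'=\calA\cap\{W=s\}$. Jensen's inequality and Proposition~\ref{prop:GD} give, for finitely supported $a$,
\[
m\sum_{\{x,y\}}J_{x,y}a_{x,y}(u_x-u_y)\le\sum_{\{x,y\}}J_{x,y}a_{x,y}^2-\log\mu(\calA').
\]
Take $a_{x,y}=\frac m2(u_x-u_y)$ on larger and larger finite sets of pairs. This yields
\[
\tfrac14m^2\,\calE(u,u)\le An-\log\mu(W=s\mid\calA).
\]
On averaging, the last term becomes $\mathsf H(W\mid X)\le n\log3$. Thus $\E[\calE(u,u)]\le Cn$.

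By {\bf C4}, each unit vector is a finite sum of vectors $y$ with $J_{0,y}>0$. The triangle inequality in $\ell^2(\Z^d)$ then gives $\sum_x(u_{x+z}-u_x)^2\le C|z|^2\calE(u,u)$ for all $z$. Averaging over cells can only decrease the left side. Using $d\ge2$, we obtain
\begin{equation}\label{eq:s4}
\Av\big[(\bar u_{x+z}-\bar u_x)^2\big]\le C|z|^2r^{-d}\le C|z|^2r^{-2}.
\end{equation}

\paragraph{Step 5: a smooth profile with discrete values is nearly constant.}
Let $q(z):=\Av[\ind{w_{x+z}\ne w_x}]$. We have $\ind{w_{x+z}\ne w_x}\le(w_{x+z}-w_x)^2$ and $(\bar u_x-mw_x)^2\le2|\bar u_x-mw_x|$. So \eqref{eq:s3} and \eqref{eq:s4} imply
\[
q(z)\le C\big(I(\eps)+|z|^2r^{-2}\big)+o(1)\qquad\text{for }|z|\le3r .
\]
This bound is quadratic in $z$, whereas $q$ is subadditive up to $o(1)$. Any $z$ with $|z|\le2r$ is a sum of $k$ lattice vectors of norm at most $3r/k$. Therefore
\begin{equation}\label{eq:s5}
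\max_{|z|\le2r}q(z)\le C\big(kI(\eps)+1/k\big)+o(1).
\end{equation}

It remains to pass from cells to blocks. Let $\widetilde M_v:=r^{-d}\sum_{x\in B_v}mw_x$. Then
\[
|M_v-\widetilde M_v|\le2d\ell/r+r^{-d}\sum_{x\in B_v}|\phi_x-mw_x| .
\]
Let $\pi_{v,v'}$ be the fraction of pairs $(x,y)\in B_v\times B_{v'}$ with $w_x\ne w_y$. Then
\[
|\widetilde M_v-\widetilde M_{v'}|\le2\pi_{v,v'},\qquad\big||\widetilde M_v|-m\big|\le2\pi_{v,v}+r^{-d}\sum_{x\in B_v}\ind{w_x=0}.
\]
For $v'\in\{v,v+e_1,v+e_2\}$, the average of $\E[\pi_{v,v'}]$ over $v\in Q_L$ is at most $4^d\max_{|z|\le2r}q(z)$. With \eqref{eq:s1} and \eqref{eq:s5} we conclude that
\[
\E[\overline Y_L]\le C\big(1/k+kI(\eps)+\ell/r\big)+o(1).
\]
Choosing $k$ large, then $\eps$ small, then $\ell$ as in Step~1, and then $r$ large, we make this less than $\eta$ for all large $L$.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem~\ref{thm:IR} and Corollary~\ref{cor:decay}}\label{sec:transient}

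Inequality \eqref{eq:GD} is Proposition~\ref{prop:GD} with $a_{x,y}=f_x-f_y$.

Let $(\calL f)_x:=\sum_yJ_{x,y}(f_x-f_y)$, so that $\calE(f,\sigma)=\sum_x(\calL f)_x\sigma_x$. This random variable is bounded and has mean zero. Let $\Gamma$ be the matrix $\langle\sigma_x;\sigma_y\rangle^+_{\beta,h}$. Replacing $f$ by $tf$ in \eqref{eq:GD} and expanding to second order in $t$ gives
\begin{equation}\label{eq:op}
(\calL f,\Gamma\calL f)\le\frac2{\beta m^2}\,(f,\calL f).
\end{equation}
For $h>0$ both $\Gamma$ and $\calL$ are convolutions with symmetric summable kernels, so \eqref{eq:op} extends to all $f\in\ell^2$. The two symbols are continuous, and that of $\calL$ is $E(p)$. Hence \eqref{eq:op} is equivalent to \eqref{eq:IR}. This proves the theorem.

For the corollary, let $\beta<\beta_c$, and let $M_B$ be the mean spin in $B$. As $h$ runs over $(0,\infty)$, the function $m(\beta,h)^2$ takes every value $t\in(0,1)$. At the corresponding field, the Griffiths inequality and \eqref{eq:IR} give
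\[
\langle M_B^2\rangle^0_\beta\le\langle M_B^2\rangle^+_{\beta,h}=t+\langle M_B;M_B\rangle^+_{\beta,h}\le t+\frac{2g(B)}{\beta t}.
\]
The choice $t=\sqrt{2g(B)/\beta}$ yields \eqref{eq:sqrt}; if this number is at least $1$, then \eqref{eq:sqrt} is trivial. For $B=\{0\}$ we get $\beta\le8g(\{0\})$, which is the bound on $\beta_c$. Left continuity of the free correlations extends \eqref{eq:sqrt} to $\beta=\beta_c$.

For $d\ge3$, split the integral defining $g(Q_N)$ at $|p|=1/N$. The bound $E(p)\ge c|p|^2$ and Parseval's identity give $g(Q_N)\le CN^{2-d}$, and \eqref{eq:decay} follows. \qed

\begin{remark}\label{rem:graphs}
Consider an infinite transitive graph with invariant, ferromagnetic, summable and irreducible couplings, whose random walk is transient. The proof of \eqref{eq:op} is unchanged. Let $\rho$ be the law of the walk at time $n$. Apply \eqref{eq:op} to $f=(\calL+t)^{-1}\rho$ and let $t\searrow0$. This gives $(\rho,\Gamma\rho)\le2(\rho,\calL^{-1}\rho)/(\beta m^2)$, and then as above
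\[
\sum_{x,y}\rho_x\rho_y\langle\sigma_x\sigma_y\rangle^0_{\beta_c}\le\sqrt{8(\rho,\calL^{-1}\rho)/\beta_c}.
\]
By transience the right side tends to zero as $n\to\infty$. If the graph is amenable, Theorem~B remains valid \cite{Rao20}, so the left side is at least $m^*(\beta_c)^2$. Thus $m^*(\beta_c)=0$ on every such amenable graph.
\end{remark}

\subsection{A substitute for the chessboard estimate}

For monotone events, positive association converts a large deviation bound into a bound on arbitrary finite sets.

\begin{lemma}\label{lem:cover}
Let $\bbP$ be a positively associated measure which is invariant under a $\Z^d$ action. Let $(\calA_v)_{v\in\Z^d}$ be the translates of an event which is either increasing or decreasing. Suppose that for all large $L$,
\[
\bbP(\calA_v\text{ occurs for at least half of the }v\in Q_L)\le e^{-AL^d}.
\]
Then $\bbP(\bigcap_{v\in V}\calA_v)\le e^{-A|V|}$ for every finite $V\subset\Z^d$.
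\end{lemma}

\begin{proof}
Let $V\ne\emptyset$ and $k:=\lceil|Q_L-V|/|V|\rceil$. Translate $V$ by $k$ independent uniform elements of the difference set $Q_L-V$. Each translate contains a given point of $Q_L$ with probability $|V|/|Q_L-V|$. So this point is covered with probability at least $1-e^{-1}>\frac12$, and some $k$ translates of $V$ cover half of $Q_L$. Positive association gives $\bbP(\bigcap_{v\in V}\calA_v)^k\le e^{-AL^d}$. Since $L^d/k\to|V|$ as $L\to\infty$, the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stability}}

Absorb $\beta$ into $J$, and set $m:=m^*[J]$ and $\gamma:=m^4/100$. Let $r$ be given by Proposition~\ref{prop:LD} with $A=12$ and $\eta=\gamma/4$. We show that $\delta:=r^{-d}$ has the required property. Suppose, on the contrary, that $\|K-J\|\le\delta$ and $m^*[K]=0$. Let $\mu_K$ be the unique Gibbs state for $K$.

By {\bf C3}, the marginal of a Gibbs state on $Q_N$ agrees with the free finite volume measure up to a factor $e^{o(N^d)}$. The free measures on $Q_N$ for $J$ and for $K$ agree up to a factor $e^{\delta N^d}$. Taking $N=r(L+1)$, we deduce from Proposition~\ref{prop:LD} that
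\begin{equation}\label{eq:LDK}
\mu_K(\overline Y_L\ge\gamma/4)\le e^{-(11-o(1))L^d}.
\end{equation}

Let $\omega$ be a sample of the free random cluster measure $\bbP$ with cluster weight $2$ and edge parameters $1-e^{-2K_{x,y}}$. This measure is translation invariant and positively associated. Since $m^*[K]=0$, all its clusters are almost surely finite. Giving the clusters $\calC$ independent fair signs $\xi_\calC$ produces a sample of $\mu_K$ (see \cite{ACCN88,Gri06}). In this coupling,
\[
M_v=\sum_\calC\xi_\calC\,c_v(\calC),\qquad c_v(\calC):=r^{-d}|\calC\cap B_v| .
\]
Define two events:
\begin{itemize}\setlength{\itemsep}{0pt}
\item $\mathcal D_v$: no cluster $\calC$ has $c_{v'}(\calC)\ge\frac34m$ for all three $v'\in\{v,v+e_1,v+e_2\}$;
\item $\mathcal U_v$: some union of at most two clusters contains at least $\frac32mr^d$ sites of $B_v$.
\end{itemize}
The first is decreasing and the second is increasing. Call $v$ \emph{bad} if either occurs, and \emph{good} otherwise.

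A good $v$ has a unique cluster $\calC_v$ with density at least $\frac34m$ in each of the three blocks. If $v$ and $v+e_i$ are both good, with $i\in\{1,2\}$, then $\calC_v=\calC_{v+e_i}$, for otherwise $\mathcal U_{v+e_i}$ would occur. An infinite nearest neighbor path of good points in the plane $\Z e_1+\Z e_2$ would thus produce an infinite cluster. We shall show that such a path exists with positive probability.

\paragraph{If $\E[Y_v\mid\omega]\le\gamma$, then $v$ is good.}
Condition on $\omega$. Let $c_1\ge c_2\ge\dots$ be the densities $c_v(\calC)$ in decreasing order, and let $\calC_1$ be a cluster with density $c_1$. We have $|M_v|\ge c_1+c_2$ with probability at least $1/4$. Hence $c_1+c_2\le m+4\gamma<\frac32m$, and $\mathcal U_v$ fails.

Next, let $S:=\sum_ic_i^2=\E[M_v^2\mid\omega]$. Since $|M_v^2-m^2|\le\min(1,2Y_v)$, we have $|S-m^2|\le2\gamma$ and
\[
2\gamma\ge\Var(M_v^2\mid\omega)=2\sum_{i\ne j}c_i^2c_j^2\ge2S(S-c_1^2).
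\]
Therefore $c_1^2\ge S-\gamma/S\ge0.96\,m^2$. For $i=1,2$,
\[
|c_v(\calC_1)-c_{v+e_i}(\calC_1)|=\big|\E[\xi_{\calC_1}(M_v-M_{v+e_i})\mid\omega]\big|\le\gamma .
\]
So $\calC_1$ has density at least $\frac34m$ in all three blocks, and $\mathcal D_v$ fails.

\paragraph{The Peierls estimate.}
If at least half of the points of $Q_L$ are bad, the last claim gives $\E[\overline Y_L\mid\omega]\ge\gamma/2$. As $\overline Y_L\le5$, the conditional probability of $\{\overline Y_L\ge\gamma/4\}$ is then at least $\gamma/20$. By \eqref{eq:LDK}, for large $L$,
\[
\bbP(\text{at least half of the points of }Q_L\text{ are bad})\le e^{-10L^d}.
\]
Lemma~\ref{lem:cover} therefore applies with $A=10$ to each of the families $(\mathcal D_v)$ and $(\mathcal U_v)$. If all points of a finite set $V$ are bad, then at least half of them are bad for the same reason. Summing over the ways of assigning a reason to each point,
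\[
\bbP(\text{all points of }V\text{ are bad})\le(2e^{-5})^{|V|}.
\]
Suppose that no infinite good path in the plane starts at the origin. Then the origin is bad, or it is surrounded by a circuit of bad points in which diagonal steps are allowed. There are at most $k8^k$ such obstructions with $k$ points. Since $\sum_{k\ge1}k(16e^{-5})^k<1$, an infinite good path exists with positive probability. This contradicts the finiteness of the clusters. \qed

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:trunc}}

Let $d\ge2$. If $m^*(\beta_c)$ were positive, Theorem~\ref{thm:stability} would give $m^*(\beta)>0$ for some $\beta<\beta_c$, contrary to the definition of $\beta_c$.

Now let $d$ be arbitrary and assume \eqref{eq:transient}. By dominated convergence, $g(Q_N)\to0$. Corollary~\ref{cor:decay} thus verifies the hypothesis of Theorem~A, and $m^*(\beta_c)=0$. For $d\ge3$ this is a second proof, which uses only Proposition~\ref{prop:GD} and Theorem~A.

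In both cases, uniqueness of the Gibbs state at $\beta_c$ follows from \cite{LML72}, and continuity of $m^*$ at the other temperatures is part of Theorem~B.

For Corollary~\ref{cor:trunc}, the Griffiths inequality gives $\beta_c(J^R)\ge\beta_c(J)$. Conversely, let $\beta>\beta_c(J)$. Since $\|J^R-J\|\to0$, Theorem~\ref{thm:stability} gives $m^*[\beta J^R]>0$ for large $R$, and so $\beta_c(J^R)\le\beta$. \qed

\appendix

\section{From the classification of states to large deviations of even observables}\label{app}

We give the standard argument which leads from Theorem~B to Lemma~\ref{lem:local}.

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Let $S_N:=\sum_{x\in Q_N}F\circ\tau_x$. The limit
\[
\psi(t):=\lim_{N\to\infty}N^{-d}\log\mu[e^{tS_N}]
\]
exists, and equals the change in the pressure caused by adding the translates of $tF$ to the interaction. The pressure is convex, and its tangent functionals are the translation invariant Gibbs states \cite[Chapter~16]{Geo11}. Hence the right derivative of $\psi$ at $0$ is the expectation of $F$ in some translation invariant Gibbs state of the original model. As $F$ is even, Theorem~B shows that this expectation is $\mu[F]$.

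Fix $t>0$ with $\psi(t)<t(\mu[F]+\eps/2)$, and let $\delta:=t\eps/2$. For large $N$, Jensen's inequality gives
\[
t\,\mu[S_N\mid\calA]\le\log\mu[e^{tS_N}]-\log\mu(\calA)\le tN^d\big(\mu[F]+\eps\big).\qedhere
\]
\end{proof}

\end{document}
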